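\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\newcommand{\hvol}{\widehat{\vol}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
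\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\oU}{\overline{U}}

\title[Local volumes and class groups]{Local Volumes and Class Groups of Threefold Klt Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest volume of a Sasaki--Einstein five-manifold with second Betti number $b$, for all sufficiently large $b$. It equals $32\pi^3/(27(b+1))$, and it is attained only by links of hypersurfaces $z_1z_2=f(z_3,z_4)$. This follows from an asymptotically optimal bound for the rank of the class group of an arbitrary threefold klt singularity in terms of its local volume. We also obtain an asymptotically optimal bound for the Picard number of a K-semistable del Pezzo surface in terms of its degree.
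\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The volume of a Sasaki--Einstein manifold is an algebraic invariant of its cone. If $M$ is a compact Sasaki--Einstein five-manifold, then the cone over $M$ is a threefold klt singularity, and its local volume in the sense of C.~Li \cite{Li18} equals $27\Vol(M)/\pi^3$, see \cite{MSY,CS18,LX18}. It is a basic problem to understand how the topology of $M$ constrains this number.

Sharp results are known when the volume is large. Bishop's theorem gives $\Vol(M)\le\pi^3$. Liu--Xu \cite{LiuXu} showed that $\Vol(M)\le 16\pi^3/27$ unless $M$ is the round sphere, and Liu \cite{Liu25} described the threefold singularities of local volume at least $9$. For complicated topology, the boundedness of K-semistable Fano cones \cite{LMS,Zhu,XZ24} implies that $\Vol(M)\to0$ as $b_2(M)\to\infty$, but it gives no rate. He--Seong--Yau \cite{HSY} raised the problem of bounding the volume by topological invariants in the toric case, and there Moraga--S\"u\ss\ \cite{MS} derived an upper bound from the Blaschke--Santal\'o inequality. In this paper we find the exact upper bound when $b_2(M)$ is large, with no assumption on symmetry or regularity.

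\begin{thm}\label{thm-SE}
There is an integer $b_0$ such that every compact connected Sasaki--Einstein five-manifold $M$ with $b=b_2(M)\ge b_0$ satisfies
\[
\Vol(M)\le\frac{32\pi^3}{27(b+1)}.
\]
If equality holds, then the cone over $M$ is a hypersurface $z_1z_2=f(z_3,z_4)$, where $f$ is a square-free form of degree $b+1$, and the weights of the Reeb field are proportional to $(b+1,b+1,2,2)$. Equality is attained for every $b\ge b_0$, on the connected sum of $b$ copies of $S^2\times S^3$.
\end{thm}

For $b=1$ the right-hand side is the bound of Liu--Xu. Our proof does not give an explicit $b_0$, and we do not know whether one can take $b_0=1$.

Theorem~\ref{thm-SE} follows from a statement about all threefold klt singularities $x\in X$. We write $\hvol(x,X)$ for the local volume and $\rho(x,X)$ for the rank of $\Cl(\cO_{X,x})$. We say that $x\in X$ is \emph{of type $cA$} if it is analytically isomorphic to a hypersurface $z_1z_2=f(z_3,z_4)$, smooth points included.

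\begin{thm}\label{thm-main}
There is an absolute constant $C$ with the following property. Let $x\in X$ be a threefold klt singularity, and let $V=\hvol(x,X)$.
\begin{enumerate}
\item If $x\in X$ is of type $cA$, then $\rho(x,X)+1\le 32/V$.
\item Otherwise, $\rho(x,X)\le 16/V+CV^{-3/4}$.
\end{enumerate}
The constants $32$ and $16$ are optimal.
\end{thm}

Part (1) is a weighted blowup computation of the kind used in \cite{LiuXu,Liu25}. The substance of the theorem is part (2), which also has a global consequence.

\begin{cor}\label{cor-dP}
There is an absolute constant $C$ such that the Picard number of every K-semistable klt del Pezzo surface $S$ satisfies
\[
\rho(S)\le \frac{16}{K_S^2}+\frac{C}{(K_S^2)^{3/4}}.
\]
For every even $k\ge2$ there is such a surface with $\rho(S)=k$ and $K_S^2=16/k$.
\end{cor}

Let us outline the proof. The stable degeneration theorem reduces the problem to K-semistable cones. We approximate the Reeb field by a rational one. The degree of the quotient surface can then be arbitrarily small even when $V$ is fixed, as observed in \cite{XZ24}. We therefore work on a level surface $U=\{\gamma=1\}$, where $\gamma$ is the equation of a bounded complement. This surface carries a polarization whose degree is comparable to $V$. Either its Seshadri constant is comparable to $\sqrt V$, or it is fibered by curves of small degree. This dichotomy goes back to \cite{EL,Nak,HK}. In the first case, a birational boundedness argument in the spirit of \cite{Jia,XZ24} and a count of lattice points show that the rank is $O(V^{-1/2})$. In the second case the cone is fibered by affine conics, and all but $O(V^{-1/2})$ of the rank comes from degenerate fibers. A valuation built from these fibers gives the optimal constants.

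\subsection*{Organization}
Section~\ref{sec-prelim} contains the reduction to cones and some elementary lemmas. In Section~\ref{sec-level} we introduce the level surface. The two cases of the dichotomy are treated in Sections~\ref{sec-large} and~\ref{sec-small}. The results stated above are proved in Section~\ref{sec-proofs}.

\section{Preliminaries}\label{sec-prelim}

We work over $\CC$. The notation $a\lesssim b$ means $a\le Cb$ for an absolute constant $C$. A \emph{divisorial valuation} is a nonnegative rational multiple of some $\ord_E$. Given a rational top form $\omega$ on a variety, the log discrepancy of $\ord_E$ with respect to $\omega$ is $1+\ord_E\omega$. This extends homogeneously to divisorial valuations, and it is unchanged when the valuation is extended to a finite field extension.

\subsection{Local volumes and stable degenerations}
The local volume of a threefold klt singularity $x\in X$ is the infimum of $A(v)^3\vol(v)$ over all valuations centered at $x$. Here $A$ is the log discrepancy, and
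\[
\vol(v)=\lim_{\lambda\to\infty}\frac{\dim\cO_{X,x}/\fa_\lambda(v)}{\lambda^3/6},\qquad \fa_\lambda(v)=\{g: v(g)\ge\lambda\}.
\]
We use the following results.
\begin{itemize}
\item The local volume is at most $27$ \cite{LiuXu}.
\item The minimizing valuation is unique up to scaling, and a quasi-\'etale Galois cover of germs multiplies the local volume by its degree \cite{XZ21}.
\item The graded ring of the minimizer defines a klt cone $o\in Y$ with an action of a torus $\TT$ and a Reeb field $\xi$. The valuation $\wt_\xi$ is the minimizer on $Y$, and $\hvol(o,Y)=\hvol(x,X)$. The cone $Y$ is also the central fiber of the degeneration of $X$ given by a divisorial valuation centered at $x$ \cite{LX18,XZ25}.
\end{itemize}

\begin{defn}\label{def-adm}
An \emph{admissible cone} is a klt threefold $Y=\Spec R$, where $R=\bigoplus_{m\ge0}R_m$, $R_0=\CC$ and $\GG_m$ acts faithfully, with the following properties. Let $o$ be the vertex, let $\wt$ be the valuation given by the grading, and put $V=\hvol(o,Y)$.
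\begin{enumerate}
\item The canonical sheaf is generated by a homogeneous form $\omega$, of weight $a>0$.
\item $a^3\vol(\wt)\le 2V$.
\item $v(g)\le 4A(v)m/a$ for all $0\neq g\in R_m$ and all divisorial valuations $v$ with a center on $Y$.
\end{enumerate}
We denote by $\tY$ the minimal resolution of $Y\setminus\{o\}$. It is crepant, since $Y\setminus\{o\}$ has only transversal Du Val singularities along finitely many orbits.
\end{defn}

\begin{prop}\label{prop-reduction}
Let $x\in X$ be a Gorenstein threefold klt singularity with stable degeneration $Y$. Then $Y$ is an admissible cone for some grading, and $\rho(x,X)\le\rk\Cl(\tY)$.
\end{prop}

\begin{proof}
We may assume that $X$ is affine and klt with $K_X\sim0$. Let $t:\cX\to\bA^1$ be the degeneration. Since $\cX\setminus Y\cong X\times\GG_m$ and $Y$ is a principal prime divisor, we have $\Cl(\cX)=\Cl(X)$. Hence $K_\cX\sim0$ and $K_Y\sim0$, which gives (1).

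By \cite[Theorem 3.10]{XZ21}, every valuation $v$ centered at $o$ satisfies
\[
A(v)\ge A(\wt_\xi)\lim_{\lambda\to\infty}\frac{\sum_i v(f_i)}{\sum_i\wt_\xi(f_i)},
\]
where $(f_i)$ is a basis of $R/\fa_\lambda(\wt_\xi)$ compatible with both valuations. Let $g$ be a nonconstant $\TT$-eigenfunction. The mean of $\wt_\xi(f_i)$ is asymptotic to $3\lambda/4$. Filtering by powers of $g$ shows that the mean of $v(f_i)$ is asymptotically at least $\lambda v(g)/(4\wt_\xi(g))$. Thus $\lct_o(g)\ge A(\wt_\xi)/(3\wt_\xi(g))$. Grade $R$ by a rational Reeb field close to $\xi$. Then (2) holds, and (3) holds for $\TT$-eigenfunctions. Any $g\in R_m$ degenerates under $\TT$ to an eigenfunction in $R_m$, so (3) follows from the semicontinuity of log canonical thresholds.

We now compare the ranks. The pair $(\cX,Y)$ is plt. Let $\cX'\to\cX$ be a small $\QQ$-factorialization. Its central fiber is normal and crepant over $Y$. Hence those of its exceptional divisors which map onto curves appear on $\tY$, and there are at most $\rk\Cl(\tY)-\rk\Cl(Y)$ of them. Let $\Lambda\subseteq\Cl(\cX)_\QQ$ consist of the classes of degree zero on the general contracted curves in these divisors. Each divisor imposes at most one condition. By the base point free theorem and the $\GG_m$-action, the classes in $\Lambda$ are $\QQ$-Cartier along $Y\setminus\{o\}$. The kernel of the restriction $\Lambda\to\Cl(Y)_\QQ$ has codimension at most $\rk\Cl(\tY)$ in $\Cl(\cX)_\QQ$. Since $o$ lies in the closure of $\{x\}\times\GG_m$, it suffices to show that the classes in this kernel are $\QQ$-Cartier at $o$.

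This is the usual Grothendieck--Lefschetz argument. Let $D$ be Cartier along $Y\setminus\{o\}$ with trivial restriction, and let $M=\cO_\cX(D)_o$. Then $H^2_\fm(M/tM)=H^2_\fm(\cO_{Y,o})=0$, so $t$ is surjective on $H^2_\fm(M)$. This module has finite length by Grothendieck's finiteness theorem, because $M$ is reflexive. Therefore it vanishes. It follows that $M/tM$ has depth at least two, so $M/tM\cong\cO_{Y,o}$ and $M$ is free.
\end{proof}

\subsection{Gauss valuations}
Let $K'$ be a function field with a top form $\omega'$, and equip $K'(y)$ with the form $\omega'\wedge dy/y$. For a valuation $v$ of $K'(y)$, define
\[
v^\circ\Big(\sum_j g_jy^j\Big)=\min_j v(g_jy^j),\qquad g_j\in K'.
\]
We call $v$ a \emph{Gauss valuation} if $v=v^\circ$.

\begin{lem}\label{lem-gauss}
Let $v$ be a divisorial valuation of $K'(y)$ which is nontrivial on $K'$, and put $\delta=A(v)-A(v|_{K'})$. Then $\delta\ge0$, with equality if and only if $v$ is a Gauss valuation. If the exponents of $g\in K'[y^{\pm1}]$ lie in an interval of length $l$, then $v^\circ(g)\le v(g)\le v^\circ(g)+l\delta$.
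\end{lem}

\begin{proof}
Over the algebraic closure of $K'$, an extension of $v$ is a Gauss valuation in the variable $y-\beta$, where $\beta$ maximizes $v(y-\beta)$. Comparing $dy/y$ with $dy/(y-\beta)$ gives $\delta=v(y-\beta)-v(y)\ge 0$. For any $\beta'$ we have $0\le v(y-\beta')-v^\circ(y-\beta')\le\delta$. The assertions follow by factoring $g$.
\end{proof}

\subsection{Two lemmas in dimension two}

\begin{lem}\label{lem-pencil}
Let $(S,\Gamma)$ be a projective lc surface pair with $K_S+\Gamma\sim_\QQ0$, and let $N\ge2$. Let $S\dashrightarrow\PP^1$ be a pencil whose general member is an irreducible rational curve. Assume that $A_{S,\Gamma}(E)\le1$ for every divisor $E$ over $S$ which dominates $\PP^1$. Then there are at most $2N$ points $P\in\PP^1$ for which some divisor $E$ over $P$ satisfies $A_{S,\Gamma}(E)\le(1-1/N)\ord_E(P)$.
\end{lem}

\begin{proof}
Resolve the pencil. The crepant boundary is effective on the generic fiber. By the canonical bundle formula \cite[Theorem 8.1]{PS}, the moduli part has nonnegative degree, so the discriminant has degree at most $2$. The coefficient of $P$ in the discriminant is $1-\inf_E A_{S,\Gamma}(E)/\ord_E(P)$. It is nonnegative, because every member of the pencil contains a curve of $S$. It is at least $1/N$ at the points in question.
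\end{proof}

\begin{lem}\label{lem-lattice}
A convex lattice polygon with no $l+1$ collinear lattice points has at most $6l$ lattice points on its boundary.
\end{lem}

\begin{proof}
No two lattice points of the polygon are congruent modulo $l$. So there are at most $l^2$ of them, and the area is at most $l^2$ by Pick's formula. The area is at least $3/8$ times the square of the lattice width \cite{FM}, so the lattice width is at most $2l$. Slice the polygon by the corresponding lattice lines. Each of the two extreme lines contains at most $l$ boundary points, and every other line contains at most two.
\end{proof}

\section{The level surface of a complement}\label{sec-level}

From here to the end of Section~\ref{sec-small}, we fix an admissible cone $Y=\Spec R$.

Let $S=\Proj R$. There is an ample $\QQ$-divisor $L$ with $R_m=H^0(S,\lfloor mL\rfloor)$. The orbifold boundary $\Delta$ has standard coefficients and has the same support as the fractional part of $L$. The pair $(S,\Delta)$ is klt and $K_S+\Delta+aL\sim0$, see \cite{Wat}. By \cite[Theorem 1.7]{Bir}, there are an absolute constant $N\ge 2$ and a divisor $\Gamma\ge\Delta$ such that $(S,\Gamma)$ is lc and $N(K_S+\Gamma)\sim0$.

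The divisor $N(\Gamma-\Delta)$ is cut out by an element of $R_{Na}$. Write this element as a power of some $\gamma\in R_e$ which is not itself a proper power, and put $\kappa=a/e$. The pair $(Y,\kappa\dv\gamma)$ is lc, and $1/N\le\kappa\le1$. We normalize degrees by
\[
\deg g=m/e\quad\text{for } g\in R_m .
\]

Let $U=\{\gamma=1\}\subset Y$ and $\mu=\mu_e$. The action map $U\times\GG_m\to Y\setminus\{\gamma=0\}$ is an \'etale $\mu$-cover. Thus $U$ has Du Val singularities, and it is irreducible because $\gamma$ is not a proper power. If $s$ is the coordinate on $\GG_m$, then $\gamma=s^e$ and
\[
\omega=s^a\,\omega_U\wedge ds/s
\]
for a generator $\omega_U$ of the canonical sheaf of $U$. We write $A_U$ for the log discrepancy with respect to $\omega_U$.

Let $\oU_0$ be the normalization of $S$ in $\CC(U)$, and let $\oU\to\oU_0$ be its minimal resolution. The surface $\oU$ contains the minimal resolution $\tU$ of $U$. Let $H$ be the pullback of $(\Gamma-\Delta)/\kappa\sim_\QQ eL$. It is ample on $\oU_0$, and its support on $\oU$ is $\oU\setminus\tU$. Since $H^2=e^3L^2$ and $L^2=\vol(\wt)$, we have
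\begin{equation}\label{eq-H2}
V\le H^2\le 2N^3V.
\end{equation}
For a divisorial valuation $w$ of $\CC(U)$, put
\[
p(w)=w(H)=\max\{-w(g|_U)/\deg g : g\in R\text{ homogeneous},\ \deg g>0\}.
\]

Every $\GG_m$-invariant divisorial valuation of $\CC(Y)$ is given on homogeneous elements by $g\mapsto w(g|_U)+c\deg g$. Here $c\in\QQ$ is its value on $\gamma$, and $w$ is unique up to $\mu$. We denote this valuation by $(w,c)$. It has a center on $Y$ if and only if $c\ge p(w)$, and the center is $o$ if and only if $c>p(w)$. Moreover,
\begin{equation}\label{eq-A}
A(w,c)=A_U(w)+\kappa c,\qquad A_U(w)=A_{S,\Gamma}(w|_{\CC(S)})\ge0.
\end{equation}
In particular, an invariant prime divisor of $\tY$ is a valuation $(w,c)$ with
\begin{equation}\label{eq-div}
A_U(w)+\kappa c=1,\qquad c=p(w)\in\{0,1,\dots,N\}.
\end{equation}

\begin{lem}\label{lem-U}
Let $w$ be a divisorial valuation of $\CC(U)$.
\begin{enumerate}
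\item For every nonzero homogeneous $g\in R$,
\[
-p(w)\deg g\le w(g|_U)\le\big(4A_U(w)/\kappa+3p(w)\big)\deg g.
\]
\item A $\mu$-eigenfunction $\phi\in\CC(U)$ with $\dv\phi+tH\ge0$ on $\oU_0$ is the restriction of a homogeneous $g\in R$ with $\deg g\le t+1$.
\item If $D\sim_\QQ H$ is effective and $\mu$-invariant, then $w(D)\le4A_U(w)/\kappa+4p(w)$.
\item Every curve $E\subseteq\oU_0\setminus U$ satisfies $A_U(E)\le p(E)$. On $\oU$ we have $\dv\omega_U\le H$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Definition~\ref{def-adm}(3) to $(w,p(w))$. For (2), choose $m\in[te,te+e)$ such that $g=s^m\phi$ is $\mu$-invariant. This function is regular where $\gamma\ne0$, and it is regular along the components of $\dv\gamma$ by \eqref{eq-div}. For (3), write $tD=tH+\dv\phi$ with $\phi$ invariant, apply (1) and (2), and let $t\to\infty$.

If $E$ is as in (4), then $\ord_E$ is proportional to the valuation $w$ of a component $(w,c)$ of $\dv\gamma$, and $A_U(w)\le1\le c=p(w)$. Hence $H-\dv\omega_U$ is effective on $\oU_0$. It is then effective on $\oU$ by the negativity lemma, since $K_{\oU}$ is nef over $\oU_0$.
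\end{proof}

Let $\varepsilon$ be the Seshadri constant of $H$ at a very general point of $\oU$, and fix $\eta=1/200$.

\section{Large Seshadri constant}\label{sec-large}

This section is devoted to the following estimate.

\begin{prop}\label{prop-large}
If $\varepsilon\ge\eta\sqrt V$, then $\rk\Cl(\tY)\lesssim V^{-1/2}$.
\end{prop}

We assume $\varepsilon\ge\eta\sqrt V$ throughout the section. Choose a rational number $t$ with $5/\varepsilon\le t\lesssim V^{-1/2}$. On the blowup of $\oU$ at two very general points, with exceptional curves $E_1$ and $E_2$, the divisor $tH-2E_1-2E_2$ is nef and big. By Kawamata--Viehweg vanishing, which on a surface needs no normal crossing hypothesis \cite{Sak}, the system $|K_{\oU}+\lceil tH\rceil|$ separates the two points. Write its sections as $\phi\,\omega_U$. Along a curve $E\subseteq\oU_0\setminus U$, the pole order of $\phi$ is at most
\[
A_U(E)-1+\lceil tp(E)\rceil\le(t+1)p(E).
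\]
By Lemma~\ref{lem-U}(2), the homogeneous elements of $R$ of degree at most $t+2$ therefore define a birational map on $U$.

Choose two of these elements, $g_1$ and $g_2$, which are algebraically independent on $U$. Define a nonzero homogeneous $J\in R$ by
\begin{equation}\label{eq-J}
d\gamma\wedge dg_1\wedge dg_2=J\omega.
\end{equation}
Then $\omega_U$ is a constant multiple of $dg_1\wedge dg_2/J$. The degrees of $g_1$, $g_2$ and $J$ are at most $d=2t+5$, and $d\lesssim V^{-1/2}$.

\begin{lem}\label{lem-open}
We have $\rk\Cl(\tU)\lesssim1$.
\end{lem}

\begin{proof}
Let $E$ be a prime divisor over $\oU$ with $A_U(E)=0$. Since $\omega_U$ has a pole along $E$, one of $g_1,g_2,J$ has nonzero order along $E$. Lemma~\ref{lem-U}(1) then gives
\begin{equation}\label{eq-pole}
p(E)\ge 1/(3d).
\end{equation}

Map $U$ birationally to a surface in $\bA^6\subset\PP^6$, using $g_1,g_2,J$ and three general linear combinations of elements of degree at most $d$. The image has degree at most $d^2H^2\lesssim1$. Up to a constant, $\omega_U$ is the restriction of a fixed rational form on $\PP^6$. By boundedness, the closure of the image has a resolution $W$ with $\rho(W)\lesssim1$ on which $\dv\omega_U$ has simple normal crossings.

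Let $W_n\to\dots\to W_0=W$ be a sequence of point blowups such that $W_n$ dominates $\oU$. Let $H_i\ge0$ be the pushforward to $W_i$ of the pullback of $H$ to $W_n$. Then $H_i$ is the pullback of $H_{i-1}$ minus $m_iE_i$ for some $m_i$, where $E_i$ is the new exceptional curve. If $M$ is the hyperplane class on $W$, then $H_0\cdot M\le dH^2$. The Hodge index theorem gives
\[
\sum_i m_i^2=H_0^2-H^2\le (dH^2)^2\lesssim V.
\]

Suppose that $E_i$ appears on $\tU$, so that $A_U(E_i)=1$ and $p(E_i)=0$. The number $A_U(E_i)$ is the sum of the log discrepancies of the two components of $\dv\omega_U$ through the center of the blowup, where a missing component counts as $1$. These are nonnegative integers, so the center lies on a curve $E$ with $A_U(E)=0$. Since $p(E_i)=0$, the number $m_i$ is the multiplicity of $H_{i-1}$ at the center. Thus $m_i\ge p(E)\ge1/(3d)$ by \eqref{eq-pole}.

The number of such $i$ is therefore $\lesssim d^2V\lesssim1$. After these curves and finitely many points are removed, $\tU$ becomes an open subset of $W$.
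\end{proof}

To count the remaining divisors, we cover them by a bounded number of toric charts.

\begin{lem}\label{lem-charts}
There are a normal birational model $S_1$ of $S$, a reduced divisor $\Sigma$ on $S_1$ with $\lesssim1$ components, and a set of $\lesssim1$ points of $\Sigma$, called nodes, with the following properties.
\begin{enumerate}
\item At each node, $(S_1,\Sigma)$ is formally a toric surface with its toric boundary. Every curve through a node which is not in $\Sigma$ is the birational transform of a curve on $S$ which is not in $\Gamma$.
\item Every prime divisor $E$ over $S$ with $A_{S,\Gamma}(E)<1$ is a component of $\Sigma$ or a toric divisor over a node.
\end{enumerate}
\end{lem}

\begin{proof}
Take the minimal resolution of $S$ and contract its exceptional $(-2)$-curves. The result has Du Val singularities, and its exceptional curves over $S$ lie in the crepant pullback of $\Gamma$. Run an MMP for its canonical class. We obtain a Mori fiber space $S'$ with Du Val singularities, and an effective crepant boundary $\Gamma'$ with $N(K_{S'}+\Gamma')\sim0$. Every curve on $S'$ outside $\Gamma'$ is a curve on $S$ outside $\Gamma$.

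If $S'$ is a del Pezzo surface, then $(S',\Gamma')$ lies in a bounded family. We take a bounded log resolution, with $\Sigma$ the union of the exceptional curves and the transform of $\Gamma'$. The nodes are the singular points of $\Sigma$.

Otherwise $S'$ is a conic bundle over $\PP^1$, and we contract its minimal resolution to a Hirzebruch surface over $\PP^1$. By Lemma~\ref{lem-pencil}, the vertical divisors with $A_{S,\Gamma}<1$ lie over at most $2N$ fibers. Consider the union of these fibers with the support of the horizontal part of $\Gamma'$. This curve has at most $2N$ singular points on each of these fibers, all of multiplicity at most $2N+1$. Take the minimal embedded resolution at those points. In the resolution graph of a plane curve singularity, the number of vertices of valency different from two is bounded in terms of the multiplicity, because the numbers of branches and of Puiseux pairs are. Contract every maximal chain of exceptional curves of valency two; this produces toric points. We let $S_1$ be the resulting surface and $\Sigma$ the total transform of the curve. The nodes are the singular points of $\Sigma$ on the chosen fibers.

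In both cases (1) holds. A divisor as in (2) is a component of $\Sigma$, or has its center where $(S_1,\Sigma)$ is toroidal and the crepant boundary is at most $\Sigma$. In the latter case the integer $A_{S_1,\Sigma}(E)\le A_{S,\Gamma}(E)$ vanishes, which gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-large}]
The open set $\{\gamma\ne0\}\subset\tY$ has the finite \'etale cover $\tU\times\GG_m$. By Lemma~\ref{lem-open}, it suffices to show that $\tY$ has $\lesssim d$ prime divisors $(w,c)$ with $c\ge1$. By \eqref{eq-A} and \eqref{eq-div}, such a divisor restricts on $\CC(S)$ to a positive integer multiple of some $\ord_E$ with $A_{S,\Gamma}(E)<1$, and it is determined by $E$. By Lemma~\ref{lem-charts}, we only need to count those for which $E$ is toric over a fixed node.

Let $\CC[[\sigma^\vee\cap\ZZ^2]]$ be the completed local ring at the node. Write $R_m=H^0(S,\lfloor mL\rfloor)\theta^m$, where $\theta$ is a homogeneous rational function of weight one. The divisor $L$ is integral along the curves through the node which are not in $\Sigma$, and the local class group is generated by the branches of $\Sigma$. So we may multiply $\theta$ by a formal meromorphic function and assume that $L$ is locally supported on $\Sigma$. Every $g\in R$ then has an expansion $\sum_{\beta\in\ZZ^3}c_\beta z^\beta$, with $z_3=\theta$. The form $\omega$ is a unit times $z^{\beta_0}\,d\log z_1\wedge d\log z_2\wedge d\log z_3$ for some $\beta_0$.

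For $n\in\sigma\times\RR$, let $v_n$ be the monomial valuation with weights $n$. Then $A(v_n)=\langle n,\beta_0\rangle$. The divisors to be counted are of the form $v_n$, for lattice points $n$ in the plane $\langle n,\beta_0\rangle=1$. Let $\Pi$ be the convex hull of these points. Every $n\in\Pi$ is nonnegative on all exponents of elements of $R$. If $\Pi$ is two-dimensional and $n$ is in its interior, then the same is true of $n-(0,0,\delta)$ for small $\delta>0$, so $v_n$ is centered at $o$. Thus either $\dim\Pi\le1$, or the points to be counted lie on the boundary of $\Pi$.

By Lemma~\ref{lem-lattice}, it remains to bound the number of collinear lattice points in $\Pi$. Suppose that $n\pm ln'\in\Pi$, where $n$ and $n'\neq0$ are lattice vectors. Every exponent $\beta$ of an element of $R$ satisfies $\langle n,\beta\rangle\ge l|\langle n',\beta\rangle|$. Expand the left side of \eqref{eq-J}. Exponents $\beta_1,\beta_2,\beta_3$ of $\gamma,g_1,g_2$ contribute only if they are linearly independent, and then $\langle n',\beta_i\rangle\ne0$ for some $i$. Hence
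\[
l\le v_n(J)+A(v_n)\le 4Nd+1,
\]
where the last inequality is Definition~\ref{def-adm}(3).
\end{proof}

\section{Small Seshadri constant}\label{sec-small}

We now treat the other case, which is responsible for the leading terms.

\begin{prop}\label{prop-small}
If $\varepsilon<\eta\sqrt V$, then either $Y$ is a hypersurface $z_1z_2=f(z_3,z_4)$, or
\[
\rk\Cl(\tY)\le16/V+CV^{-3/4}
\]
for an absolute constant $C$.
\end{prop}

We assume $\varepsilon<\eta\sqrt V$ throughout the section.

\subsection{The conic fibration}
The surface $\oU$ is covered by a family of integral curves $F$, each with a point of multiplicity $m$, such that $H\cdot F<m\eta\sqrt V$. By \cite[Corollary 1.2]{EL} we have $F^2\ge m(m-1)$. The Hodge index theorem and \eqref{eq-H2} give $F^2<\eta^2m^2$. Hence $m=1$ and $F^2=0$, and $F$ is the general fiber of a morphism $\varphi:\oU\to B$ with connected fibers onto a smooth projective curve. If $F'$ is a $\mu$-translate of $F$, the Hodge index theorem gives $(F+F')^2<1$. So $F\cdot F'=0$, and $\varphi$ is $\mu$-equivariant. Since $S$ is rational, $B/\mu\cong\PP^1$.

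Put $h=H\cdot F$ and $\tau=H^2/(2h)$. Then
\begin{equation}\label{eq-htau}
h<\eta\sqrt V<1/32,\qquad \tau>\sqrt V/(2\eta)>100h.
\end{equation}
The class $H-\frac\tau2F$ has positive square and positive degree against $H$, so it is big.

\begin{lem}\label{lem-fiber}
We have $F\cong\PP^1$ and $F\cap\tU\cong\GG_m$. The form $\omega_U$ has a simple pole along each horizontal component of $\oU\setminus\tU$.
\end{lem}

\begin{proof}
Let $E$ be such a component. Then $p(E)\le h$, so $A_U(E)\in\{0,1\}$ by Lemma~\ref{lem-U}(4). Suppose that $A_U(E)=1$. By the same lemma, $E$ is exceptional over $\oU_0$, so $H\cdot E=0$, and
\[
-E^2-2\le \dv\omega_U\cdot E\le(H-p(E)E)\cdot E=-p(E)E^2.
\]
Thus $E^2\ge-2$. Choose $D\sim_\QQ H$ with $D\ge\frac\tau2F$. The coefficient of $E$ in $D$ is at most $D\cdot F=h$. Therefore $0=D\cdot E\ge\tau/2-2h$, contradicting \eqref{eq-htau}.

So $K_{\oU}\cdot F$ is minus the number of points of $F\setminus\tU$. This set is nonempty since $h>0$, and the lemma follows by adjunction.
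\end{proof}

Let $K=\CC(B)(s)^\mu\subset\CC(Y)$. The generic fiber of $\tY$ over $K$ is a smooth conic with two geometric points removed. Let $K'/K$ be the field of definition of these points, of degree at most two. Then
\[
\CC(Y)\otimes_KK'=K'(y),\qquad R\subset K'[y^{\pm1}],\qquad \omega=\omega'\wedge dy/y
\]
for a $2$-form $\omega'$ on $K'$. For $g\in R$ we write $g=\sum_jg_jy^j$. The terms of this sum do not change when $y$ is multiplied by an element of $K'$. If $g$ is homogeneous, then $g|_F$ has at most $h\deg g$ poles, so the exponents $j$ lie in an interval of length $h\deg g$.

If $K'\neq K$, the Galois involution exchanges $g_jy^j$ with $g_{-j}y^{-j}$ and sends $\omega'$ to $-\omega'$. In either case $\omega'$ defines a log discrepancy function $A_K$ on the divisorial valuations of $K$. If $u$ has value group $\ZZ$, then $A_K(u)\in\frac12\ZZ$, and $A_K(u)\notin\ZZ$ exactly when $u$ ramifies in $K'$.

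In the same way, the square of the residue of $\omega_U$ along the punctures is a rational quadratic differential on $B$. Write its order at $P\in B$ as $2\alpha_P-2$. Then $\alpha_P$ is the value of $A_U$ on the Gauss valuations extending $\ord_P$, so $\alpha_P\in\frac12\ZZ_{\ge0}$. The invariant divisorial valuations of $K$ have the form $(m\ord_P,c)$, and
\begin{equation}\label{eq-AK}
A_K(m\ord_P,c)=m\alpha_P+\kappa c,\qquad \sum_{P\in B}(1-\alpha_P)\le2.
\end{equation}

We will use the following consequence of Lemma~\ref{lem-U}(3). Suppose that $w$ restricts to $m\ord_P$ on $\CC(B)$, and let $n$ be the size of the $\mu$-orbit of $P$. Averaging a divisor $D\sim_\QQ H$ with $D\ge\frac\tau2\varphi^*P$ over $\mu$, we get
\begin{equation}\label{eq-izumi}
\frac{m\tau}{2n}\le 4A_U(w)/\kappa+4p(w).
\end{equation}

\subsection{Counting divisors}
An invariant prime divisor $D$ of $\tY$ \emph{lies over} $P$ if $D|_K=(m\ord_P,c)$ with $m>0$. We call $c/m$ the \emph{slope} of this restriction. Let $\cU_P$ be the set of restrictions to $K$ of the divisors over $P$. It is finite and depends only on the image of $P$ in $B/\mu$. It is nonempty, because the fiber $\varphi^*P$ is not contracted on $\oU_0$.

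\begin{lem}\label{lem-positive}
Every $u\in\cU_P$ satisfies $A_K(u)\in\{\frac12,1\}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-gauss} and \eqref{eq-AK}, we only have to exclude that $c=0$ and $\alpha_P=0$. Suppose this happens. Then a curve of $\tU$ lies over $P$. Let $w$ be its valuation, rescaled to restrict to $\ord_P$. We have $p(w)=0$ and $A_U(w)\le1$. By Lemma~\ref{lem-gauss}, the Gauss valuation $w^\circ$ satisfies $A_U(w^\circ)=0$ and $p(w^\circ)\le h$. So \eqref{eq-izumi} gives $\tau\le8nh$, where $n$ is the size of the orbit of $P$.

To bound $n$, let $\lambda_Q$ be the largest number with $H\ge\lambda_Q\varphi^*Q$, for $Q\in B$. Then $\sum_Q\lambda_Q\le H^2/h=2\tau$. Some component $E$ of $\varphi^*Q$ has coefficient zero in $H-\lambda_Q\varphi^*Q$. If $E$ is exceptional over $\oU_0$, then it has degree zero on this effective divisor, so the adjacent components also have coefficient zero. Hence we may take $E$ to be non-exceptional. Lemma~\ref{lem-U}(4) then gives $\alpha_Q\le\max\{1,\lambda_Q\}$. Now \eqref{eq-AK} yields $n\le2+2\tau$. Thus $\tau\le16h(1+\tau)$, which contradicts \eqref{eq-htau}.
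\end{proof}

Call $P\in B/\mu$ \emph{special} if $\alpha_P=\frac12$ or if some element of $\cU_P$ has $c>0$. Apply Lemma~\ref{lem-pencil} to $S\dashrightarrow B/\mu$, using \eqref{eq-A}, \eqref{eq-div} and Lemma~\ref{lem-fiber}. It shows that there are at most $2N$ special points.

\begin{lem}\label{lem-restrictions}
If $P$ is not special, then $\cU_P$ has one element, and its log discrepancy is $1$. If $P$ is special, then $\#\cU_P\lesssim V^{-1/2}$.
\end{lem}

\begin{proof}
Let $u=(m\ord_P,c)\in\cU_P$. If $c=0$, then $m$ is an integer and $m\alpha_P\in\{\frac12,1\}$. This gives $m\le2$, and it proves the first assertion.

Assume $1\le c\le N$, and let $n$ be the size of the orbit of $P$. The stabilizer of $P$ is $\mu_{e/n}$. So there is an eigenfunction $\phi\in\CC(B)$ which is a unit at $P$ and satisfies $s^{e/n}\phi\in K$. As $u$ is integer valued, $c/n$ is an integer. Hence $n\le N$, and \eqref{eq-izumi} and \eqref{eq-div} give $m\le8N^2/\tau\lesssim V^{-1/2}$. There is also an eigenfunction with a simple zero at $P$. It shows in the same way that $c$ determines $m$ modulo $\ZZ$.
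\end{proof}

\begin{lem}\label{lem-three}
Suppose that $u\in\cU_P$ is the restriction of at least three divisors of $\tY$. Then $A_K(u)=1$, and every other element of $\cU_P$ with log discrepancy $1$ has larger slope than $u$. In particular, there is at most one such $u$ for each $P$.
\end{lem}

\begin{proof}
Suppose that $A_K(u)=\frac12$. Then $u$ has value group $\ZZ$ and ramifies in $K'$. Pass to the completed maximal unramified extension $\Bbbk((\pi))$ of $K$ at $u$. The conic acquires a coordinate $z$ in which the punctures are $z^2=\pi$, and $dy/y=\pm2\sqrt\pi\,dz/(z^2-\pi)$. A divisor with restriction $u$ extends to an integer valued valuation $v$. This is the Gauss valuation in $z-\beta$ with $v(z-\beta)=r$, for some $\beta\in\Bbbk((\pi))$ and $r\in\ZZ$. Its log discrepancy is $1+r-v(z^2-\pi)$. So $r=\min\{2v(z),1\}$. Since $r\ge v(z)$, this leaves only the two Gauss valuations in $z$ with $v(z)=0$ and $v(z)=1$.

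Hence $A_K(u)=1$, and the divisors with restriction $u$ are Gauss valuations by Lemma~\ref{lem-gauss}. Extend three of them to $K'(y)$ over the same extension of $u$. Let $v$ be the one whose value on $y$ lies between the other two. Let $g\in R$ be homogeneous of positive degree. The two outer valuations are nonnegative on each $g_jy^j$, so $v(g_jy^j)>0$ for $j\ne0$.

Let $u_1\in\cU_P$ be another element with $A_K(u_1)=1$. It is not proportional to $u$, so its slope is different. It extends to a Gauss valuation with a center on $Y$, so $u_1(g_0)\ge0$. The term $g_0$ lies in $K$ and is homogeneous of the same degree as $g$. If $u_1$ had smaller slope than $u$, we would get $u(g_0)>0$. Then $v$ would be centered at $o$, which is impossible for a divisor of $\tY$.
\end{proof}

For each $P\in B/\mu$, let $u_P$ be the element of $\cU_P$ in Lemma~\ref{lem-three} if there is one, and an element of smallest slope otherwise. Let $\bar u_P$ be the multiple of $u_P$ with value group $\ZZ$, and put $b_P=1-A_K(\bar u_P)\in\{0,\frac12\}$. If $A_K(u_P)=1$, let $k_P+1$ be the number of divisors of $\tY$ with restriction $u_P$. Otherwise put $k_P=0$. Finally, let
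\[
k=\sum_{P\in B/\mu}k_P .
\]

\begin{lem}\label{lem-rank}
We have $\rk\Cl(\tY)\le k+CV^{-1/2}$ for an absolute constant $C$.
\end{lem}

\begin{proof}
Let $B^\circ\subsetneq B$ be an invariant open set over which $\tU$ is smooth with fibers $\GG_m$. The rational class group of the corresponding open subset of $\tY$ is a quotient of $\Cl(B^\circ)_\QQ^\mu=0$. So $\Cl(\tY)_\QQ$ is generated by the divisors over $B\setminus B^\circ$, together with at most two divisors coming from the punctures. The rational functions on $B/\mu\cong\PP^1$ give one relation for each of these fibers but one. If $n_P$ denotes the number of divisors over $P$, it follows that
\[
\rk\Cl(\tY)\le3+\sum_{P\in B/\mu}(n_P-1).
\]
By Lemmas~\ref{lem-restrictions} and~\ref{lem-three}, we have $n_P-1=k_P$ if $P$ is not special, and $n_P\le k_P+2\,\#\cU_P$ in general.
\end{proof}

The next lemma shows that the functions on $Y$ must vanish along the degenerate fibers.

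\begin{lem}\label{lem-vanishing}
For each extension $u'$ of $\bar u_P$ to $K'$ there is a Gauss valuation $v_{u'}$ extending $u'$ such that
\[
v_{u'}(g_jy^j)\ge |j|k_P/2-b_Ph\deg g
\]
for all homogeneous $g\in R$ and all $j$. These valuations can be chosen $\GG_m$-invariant on $\CC(Y)$ and compatible with the Galois involution.
\end{lem}

\begin{proof}
If $A_K(u_P)=\frac12$, choose a divisor with restriction $u_P$. It ramifies in $K'(y)$, so it has a unique extension $v$. We take $v^\circ$ and apply Lemma~\ref{lem-gauss} with $\delta=\frac12$.

Let $A_K(u_P)=1$. Consider all extensions of the $k_P+1$ divisors which restrict to a multiple of $u'$, and rescale them to restrict to $u'$. They are Gauss valuations and are nonnegative on $R$. If $u_P=\bar u_P$, then $u_P$ is unramified, and their values on $y$ include $k_P+1$ distinct integers. If $u_P=2\bar u_P$, their values on $y$ lie in $\frac12\ZZ$. In this case the involution acts on these values by a reflection, so there are at least $2k_P+1$ of them. In both cases the values span an interval of length at least $k_P$. We let $v_{u'}(y)$ be its midpoint.
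\end{proof}

\subsection{The volume estimate}

\begin{proof}[Proof of Proposition~\ref{prop-small}]
By Lemma~\ref{lem-rank}, we have to bound $k$. We may assume that $k>8$.

\smallskip\noindent\emph{Step 1: the base is a quotient singularity.}
We first show that some $u_P$ has positive slope. Suppose not. Then $\bar u_P=(\ord_P,0)$ and $b_P=1-\alpha_P$ for all $P$. Let $g\in R$ be general of large and divisible degree. Its extreme exponents $j_+>0>j_-$ satisfy $j_+-j_-=h\deg g$. If some $b_P$ is nonzero, then $K'\ne K$ and $j_+=-j_-$. The element $g_{j_+}^{|j_-|}g_{j_-}^{j_+}$ lies in $K$ and is homogeneous, so it restricts to a rational function on $B$. By Lemma~\ref{lem-vanishing}, its order at each $P\in B$ is at least $j_+|j_-|(k_P-4b_P)$. Summing over $B$ and using \eqref{eq-AK} gives $k\le8$, a contradiction.

Consider the ring spanned by the homogeneous elements of $K$ on which all $u_P$ are nonnegative. It is the section ring of a $\QQ$-divisor on $B/\mu$, and we have just shown that this divisor has positive degree. Its spectrum $Z$ is a normal surface cone with function field $K$. The invariant prime divisors $Z_P$ of $Z$ are given by the valuations $\bar u_P$. Put
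\[
B_Z=\sum_Pb_PZ_P,\qquad \Phi=\sum_Pk_PZ_P.
\]
Then $A_K$ is the log discrepancy function of $(Z,B_Z)$. Since $\gamma$ vanishes at the vertex of $Z$, formula \eqref{eq-AK} shows that this pair is klt. Hence $Z=\bA^2/G$ for a finite group $G$ acting freely outside the origin.

Let $u$ be the restriction to $K$ of the order of vanishing at $0\in\bA^2$, and put $\beta=u(B_Z)$. The valuation $u$ is $\GG_m$-invariant, its volume on $Z$ is $1/|G|$, and $u(Z_P)\ge1$ for all $P$. Therefore
\[
A_K(u)=2-\beta>0,\qquad u(\Phi)\ge k,\qquad \beta=0\ \text{ or }\ \beta\ge\tfrac12.
\]

\smallskip\noindent\emph{Step 2: a valuation centered at $o$.}
Let $\nu:Z'\to Z$ be the normalization of $Z$ in $K'$. Its branch curves are exactly the components of $B_Z$. So $Z'$ is a klt surface cone and $\Cl(Z')$ is finite.

We attach a Gauss valuation to each prime divisor $Q$ of $Z'$. If $Q$ lies over some $Z_P$, we use Lemma~\ref{lem-vanishing}. Otherwise $\tY$ is smooth with fibers $\GG_m$ over the generic point of $\nu(Q)$, and we use the unique divisor of $\tY$ over $\nu(Q)$. Normalize this valuation to extend $\ord_Q$, and let $c_Q$ be its value on $y$. With $\Theta=\sum_Qc_QQ$, every homogeneous $g\in R$ satisfies
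\begin{equation}\label{eq-divisor}
\dv(g_j)+j\Theta\ge\nu^*\big(|j|\Phi/2-h\deg(g)B_Z\big).
\end{equation}

Choose an extension $u'$ of $u$ to $K'$, and let $v$ be the Gauss valuation over $u'$ with $v(y)=u'(\Theta)$. This construction does not change when $y$ is multiplied by an element of $K'$, so $v$ is $\GG_m$-invariant on $\CC(Y)$. We have $A(v)=2-\beta$. By \eqref{eq-divisor}, $v(g)\ge-2h\deg g$. Define $v_1$ on homogeneous elements by
\[
v_1(g)=v(g)+\sqrt h\,\deg g.
\]
Since $h<1/16$, we get $v_1(g)\ge\frac12\sqrt h\,\deg g$. Thus $v_1$ is centered at $o$, and $A(v_1)\le2-\beta+\sqrt h$ by \eqref{eq-A}.

\smallskip\noindent\emph{Step 3: the volume of $v_1$.}
In this step the $O$-terms may depend on $Y$, but not on $\lambda$ or $j$. Put $t=2\lambda/\sqrt h$, and let $R_{\le t}$ be the span of the homogeneous elements of degree at most $t$. The ideal $\fa_\lambda(v_1)$ contains all homogeneous elements of larger degree. So its colength is at most the codimension of $\{v\ge\lambda\}$ in $R_{\le t}$.

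Fixed multiples of $\Theta$, $\Phi$ and $B_Z$ are principal. By \eqref{eq-divisor}, there are therefore $\psi_j\in K'$ such that $g_j\in\psi_j\cO(Z')$ for all $g\in R_{\le t}$, and
\[
u'(\psi_j)+ju'(\Theta)\ge|j|k/2-2ht-O(1)
\]
for every extension $u'$ of $u$. Hence $v(g)\ge\lambda$ as soon as
\[
g_j\in\psi_j\,\fa_{\lambda_j}(u)\,\cO(Z')\quad\text{for all }j,\qquad\text{where }\lambda_j=(1+4\sqrt h)\lambda-|j|k/2+O(1).
\]
For given $j$, this is no condition if $\lambda_j\le0$, and otherwise it has codimension at most
\[
[K':K]\,\frac{\lambda_j^2}{2|G|}+O(\lambda).
\]
If $K'\ne K$, the conditions for $j\ge0$ suffice. Indeed, the involution exchanges $g_jy^j$ with $g_{-j}y^{-j}$, and it permutes the valuations $v$ obtained from the extensions of $u$. In both cases, summing over $j$ gives
\[
\dim R/\fa_\lambda(v_1)\le\frac{4(1+4\sqrt h)^3}{k|G|}\cdot\frac{\lambda^3}{6}+O(\lambda^2).
\]
Consequently
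\[
V\le A(v_1)^3\vol(v_1)\le\frac{4(2-\beta+\sqrt h)^3(1+4\sqrt h)^3}{k|G|}.
\]
If $|G|\ge2$ or $\beta\ge\frac12$, then $4(2-\beta)^3/|G|\le16$. As $\sqrt h\le V^{1/4}$, we obtain $k\le16/V+CV^{-3/4}$, as required.

\smallskip\noindent\emph{Step 4: the case $Z=\bA^2$ and $B_Z=0$.}
Now $\nu$ is unramified in codimension one, so $K'=K$. Every element of $\cU_P$ then has log discrepancy $1$, and $u_P$ has the smallest slope by Lemma~\ref{lem-three}. It follows that every prime divisor of $\tY$ which is nontrivial on $K$ restricts to an integer valued valuation with a center on $Z$ and with log discrepancy at most $1$. Since $Z$ is smooth, this restriction is $\ord_Q$ for a curve $Q\subset Z$. By Lemma~\ref{lem-gauss}, the divisor is a Gauss valuation.

Every curve $Q$ occurs in this way. Let $c_-(Q)\le c_+(Q)$ be the extreme values on $y$ of the divisors over $Q$. After multiplying $y$ by an element of $K$, we may assume that $c_-(Q)=0$ for all $Q$. Let $f$ be an equation of $\sum_Qc_+(Q)Q$. Then $R=\cO(\tY)$ consists of the sums $\sum_jg_jy^j$ with $g_j\in\cO(Z)$ and $g_jf^j\in\cO(Z)$. That is, $R=\cO(Z)[y,f/y]$, and $Y$ is the hypersurface $z_1z_2=f(z_3,z_4)$.
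\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

We first recall the extremal examples. For $k\ge2$, let
\[
Y_k=\{z_1z_2=z_3^k+z_4^k\}.
\]
By \cite[Section 8]{CS19}, this hypersurface carries a Ricci-flat K\"ahler cone metric whose Reeb field has weights proportional to $(k,k,2,2)$. Its link is the connected sum of $k-1$ copies of $S^2\times S^3$. The valuation with these weights has log discrepancy $4$ and volume $1/(2k)$. Hence
\begin{equation}\label{eq-example}
\hvol(o,Y_k)=32/k,\qquad \rho(o,Y_k)=k-1.
\end{equation}
For $k=2l$, the quotient $S_k\subset\PP(l,l,1,1)$ of $Y_k$ is a K\"ahler--Einstein del Pezzo surface with $-K_{S_k}=\cO(2)$. Thus $K_{S_k}^2=16/k$ and $\rho(S_k)=k$.

More generally, let $S$ be any K-semistable klt del Pezzo surface. Its anticanonical cone $\Spec\bigoplus_mH^0(S,-mK_S)$ has local volume $K_S^2$ by \cite{LX20,XZ21}, and its class group has rank $\rho(S)-1$. A divisor of log discrepancy $1$ is centered at the vertex. So the cone is not of type $cA$, because a compound Du Val point has minimal log discrepancy at least $2$.

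\begin{proof}[Proof of Theorem~\ref{thm-main}]
(1) Let $k$ be the multiplicity of $f$, and let $f_k$ be its leading form. The rank of the class group of the completed local ring is one less than the number of distinct irreducible factors of $f$, see \cite[Section 5]{IW}. Hence $\rho(x,X)+1\le k$. The weights $(k,k,2,2)$ define a valuation whose graded ring is the coordinate ring of $z_1z_2=f_k(z_3,z_4)$. It has log discrepancy $4$ and volume $1/(2k)$, so $V\le32/k$.

(2) Assume first that $X$ is Gorenstein, and let $Y$ be its stable degeneration. If $Y$ is a hypersurface $z_1z_2=f(z_3,z_4)$, then by semicontinuity $x\in X$ is smooth or is a hypersurface singularity whose Hessian has rank at least two. It is then of type $cA$ by the splitting lemma. Otherwise the bound follows from Propositions~\ref{prop-reduction}, \ref{prop-large} and~\ref{prop-small}, since $V\le27$.

If $X$ is not Gorenstein, let $x'\in X'$ be its index one cover, with local volume $V'\ge2V$. By (1) and the Gorenstein case,
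\[
\rho(x,X)\le\rho(x',X')\le32/V'+C(V')^{-3/4}\le16/V+CV^{-3/4}.
\]

The constant $32$ is optimal by \eqref{eq-example}. The anticanonical cones over the surfaces $S_k$ show that $16$ is optimal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-dP}]
Apply Theorem~\ref{thm-main}(2) to the anticanonical cone over $S$, and enlarge $C$. The examples are the surfaces $S_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-SE}]
Let $o\in Y$ be the cone over $M$, with Reeb field $\xi$. It is an isolated klt singularity, $\wt_\xi$ is its minimizer, and $V=\hvol(o,Y)=27\Vol(M)/\pi^3$ \cite{MSY,CS18,LX18}. If $S$ is the quotient of $Y$ by a rational Reeb field, then both $b$ and $\rho(o,Y)$ equal $\rho(S)-1$.

Suppose that $V\ge32/(b+1)$. If $Y$ is not of type $cA$, then Theorem~\ref{thm-main}(2) gives
\[
b\le(b+1)/2+C(b+1)^{3/4}.
\]
We choose $b_0$ so that this fails for all $b\ge b_0$. Then $Y$ is of type $cA$. In the notation of the proof of Theorem~\ref{thm-main}(1), we have
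\[
32/(b+1)\le V\le32/k\le32/(b+1).
\]
So $V=32/(b+1)$ and $k=b+1$, which proves the inequality. Moreover, the valuation with weights $(k,k,2,2)$ is a minimizer. By uniqueness it is proportional to $\wt_\xi$, whose graded ring is $\cO(Y)$. Thus $Y$ is the hypersurface $z_1z_2=f_k(z_3,z_4)$ with the stated Reeb field. The form $f_k$ is square-free because the singularity is isolated. Finally, the link of $Y_{b+1}$ attains equality by \eqref{eq-example}.
\end{proof}

\end{document}
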